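\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\rd}{{\rm d}}
\newcommand{\p}{\partial}
\newcommand{\fsl}{{\mathfrak s}{\mathfrak l}}
\newcommand{\fgl}{{\mathfrak g}{\mathfrak l}}
\newcommand{\wro}[2]{\langle #1,#2\rangle}

\title[Scalar flag curvature and bounded geometry]{Noncompact Finsler manifolds of scalar flag curvature and bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

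\begin{document}

\begin{abstract}
We classify the simply connected, noncompact, forward complete Finsler manifolds of scalar flag curvature and bounded geometry in dimension at least three: up to the differential of a function, they are Minkowski spaces and hyperbolic spaces. The metric need not be reversible, the curvature may change sign, and no group action is assumed. The proof studies a torsion-free connection on the space of geodesics by means of estimates along large geodesic spheres. As an application, we determine the noncompact homogeneous Finsler manifolds of scalar flag curvature: their universal covers are Minkowski spaces, or hyperbolic spaces perturbed by a multiple of the differential of a Busemann function.
\end{abstract}

\keywords{Finsler metrics, scalar flag curvature, homogeneous spaces, Segre structures, Hilbert's fourth problem}

\maketitle

\noindent MSC2020: 53C60, 53C24, 53C10, 53C30

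\bigskip
{\bf Convention}
\begin{itemize}
\item[1.] Manifolds are connected and of class $C^\infty$. A Finsler metric $F$ is smooth off the zero section and strongly convex, but possibly irreversible. A Minkowski space is a vector space with a translation invariant Finsler metric.
\item[2.] The dimension of $M$ is $n=m+1\geq 3$. We write $SM$ for the unit sphere bundle, $X$ for the geodesic vector field on $SM$, $\varphi_t$ for its flow and $g_v$ for the fundamental tensor at $v\in SM$. A tensor on $SM$ is called \emph{invariant} if it is preserved by $\varphi_t$.
\item[3.] A decomposable tensor $h\otimes a$ is often abbreviated to $ha$.
\item[4.] The letter $C$ stands for positive constants, whose values may change from line to line.
\end{itemize}

\section{Introduction}

A Finsler metric has \emph{scalar flag curvature} if the curvature of a flag depends only on its flagpole, so that it is a function $K$ on $SM$. For a Riemannian metric in dimension at least three, Schur's lemma then forces $K$ to be constant, and the complete simply connected examples are the three classical geometries. The Finsler class is far larger. It contains every metric on a convex domain whose geodesics are straight lines, that is, every regular solution of Hilbert's fourth problem, and these depend on arbitrary functions (see \cite{Po}). It is also closed under adding a small closed 1-form. To characterize the manifolds in this class is a basic problem of Finsler geometry (see the introduction of \cite{MS}).

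The known global results restrict either the curvature or the form of the metric. Akbar-Zadeh \cite{AZ} considered complete metrics with constant $K\leq 0$. He showed that they are Riemannian or locally Minkowski, provided that the Cartan tensor and its vertical derivative are bounded. Mo and Shen \cite{MS} allowed $K$ to vary in dimension at least three. They proved that the metric is of Randers type if $K<0$ on a closed manifold, or if $K\leq -1$ on a complete manifold whose Matsumoto tensor grows slowly. \'Alvarez Paiva and Barbosa Gomes \cite{AB} proved that a periodic solution of Hilbert's fourth problem is the sum of a norm and a closed 1-form. There are further classifications for square metrics on closed manifolds \cite{SY} and for projectively flat metrics of constant curvature \cite{LZ}, and Feng \cite{Fe} has recently found a local normal form for Randers metrics of scalar flag curvature.

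Our aim is to remove all restrictions of these two kinds, on manifolds that need not have compact quotients. What remains is a uniformity hypothesis.

\begin{definition}\label{d.bounded}
A Finsler manifold has \emph{bounded geometry} if
\begin{itemize}
\item[(i)] $g_v\leq C\, g_{w}$ whenever $v,w\in SM$ have the same base point; and
\item[(ii)] the torsion and curvature tensors of the Cartan connection, and each of their iterated horizontal and vertical covariant derivatives, are bounded on $SM$.
\end{itemize}
\end{definition}

Forward completeness and bounded geometry are automatic when the isometry group acts cocompactly. The group need not be discrete or unimodular. Our main result is the following.

\begin{theorem}\label{t.main}
Let $(M,F)$ be a simply connected, noncompact, forward complete Finsler manifold of dimension $n\geq 3$ with bounded geometry. Then $F$ has scalar flag curvature if and only if $F=F_0+\rd f$ for a smooth function $f$, where $(M,F_0)$ is
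\begin{itemize}
\item[(a)] a Minkowski space; or
\item[(b)] a Riemannian hyperbolic space of constant negative curvature.
\end{itemize}
\end{theorem}

None of the hypotheses can simply be dropped. Every Finsler surface has scalar flag curvature. The construction of \cite{Po} gives infinite-dimensional families of examples on the sphere, about which we prove nothing here. The Hilbert metric of a smooth strongly convex domain is complete with $K=-1$, and it is of the above form only for an ellipsoid. Our proof uses finitely many of the derivatives in Definition \ref{d.bounded} (ii), though more than \cite{AZ} and \cite{MS} need in their special cases.

Theorem \ref{t.main} settles the classification of noncompact homogeneous spaces of scalar flag curvature. To our knowledge, this was open even for left-invariant metrics on solvable Lie groups.

\begin{theorem}\label{t.homogeneous}
Let $(M,F)$ be a homogeneous Finsler manifold of dimension $n\geq 3$ whose universal cover is noncompact. Then $F$ has scalar flag curvature if and only if the universal cover is isometric to
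\begin{itemize}
\item[(a)] a Minkowski space; or
\item[(b)] a hyperbolic space with the metric $F_0+c\,\rd b$, where $F_0$ is Riemannian of constant negative curvature, $b$ is a Busemann function of $F_0$ and $|c|<1$.
\end{itemize}
\end{theorem}

It also determines the solutions of Hilbert's fourth problem that have bounded geometry.

\begin{corollary}\label{c.Hilbert}
Suppose that a convex domain $\Omega\subset\R^n$, $n\geq 3$, carries a forward complete Finsler metric of bounded geometry whose geodesics are straight. Then $\Omega$ is projectively equivalent to $\R^n$ or to a ball. Up to the differential of a function, the metric is a Minkowski norm in the first case and a multiple of the Klein metric in the second.
\end{corollary}

Let us describe the proof. Scalar flag curvature reduces the Jacobi equation to the single equation $h''+Kh=0$. Consequently, the space of geodesics carries a Segre structure with a torsion-free connection. This structure is due to Grossman \cite{Gro}, in the setting of path geometries, and related structures in Finsler geometry are studied in \cite{Br}, \cite{CDT} and \cite{Ma}. Several tensors derived from the connection solve the Jacobi equation and are bounded. The idea of exploiting such bounded solutions comes from \cite{AZ} and \cite{MS}, where negative curvature makes them vanish. Without a sign condition, they may be nonzero on an open set of geodesics. Since the geodesic flow need not be recurrent, they may also decay at both ends of each of these geodesics. Handling this situation is the main new step. We show that a bounded solution is uniformly close to being tangent to all large geodesic spheres, and we differentiate this estimate along the spheres. Together with a scaling argument, this proves that the direction of the bounded solution is parallel, from which projective flatness follows.

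The connection is constructed in Section \ref{s.connection} and its curvature is computed in Section \ref{s.curvature}. The algebra in these two sections belongs to the standard theory of almost Grassmannian structures (see \cite{BE} and \cite{CSl}), and we include the proofs in the form that we need. Section \ref{s.Jacobi} contains the estimates. We prove Theorem \ref{t.main} in Section \ref{s.proof} and deduce Theorem \ref{t.homogeneous} and Corollary \ref{c.Hilbert} in Section \ref{s.homogeneous}.

\section{A connection on the space of geodesics}\label{s.connection}

From here to the end of Section \ref{s.proof}, the manifold $(M,F)$ satisfies the hypotheses of Theorem \ref{t.main} and has scalar flag curvature $K$. By Definition \ref{d.bounded} (i), the metric $F$ is bi-Lipschitz to a complete Riemannian metric. Hence $\varphi_t$ is defined for all $t\in\R$ and the Sasaki metric of $SM$ is complete. For the basic facts of Finsler geometry, we refer to \cite{BCS} and \cite{CS}.

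\begin{notation}\label{n.HN}
Let $v\in SM$ have base point $p$.
\begin{itemize}
\item[(i)] Let $N_v\subset T_pM$ be the $g_v$-orthogonal complement of $v$. This defines a bundle $N$ of rank $m$ on $SM$ with a metric $g$. The flow acts on $N$ isometrically by parallel transport.
\item[(ii)] Let $H_v$ be the space of solutions of
\begin{equation}\label{e.Jacobi}
h''(t)+K(\varphi_tv)\,h(t)=0.
\end{equation}
The initial values $(h(0),h'(0))$ trivialize the bundle $H$ and give it a norm. The flow acts on $H$ by shifting the parameter. It preserves the Wronskian $\wro{h}{k}=hk'-h'k$, which we use to identify $H$ with $H^*$.
\item[(iii)] Let $e_t\in H_v$ be the solution with $e_t(t)=0$ and $e_t'(t)=1$, so that $\wro{h}{e_t}=h(t)$. We regard $e:=e_0$ as a section of $H$.
\item[(iv)] Let $\xi\subset T(SM)$ be the kernel of the Hilbert form. Then $\xi_v$ is the space of normal Jacobi fields along the geodesic of $v$. These are spanned by the products of solutions of \eqref{e.Jacobi} with parallel normal fields. Thus $\xi=H\otimes N$, compatibly with the flow.
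\item[(v)] A \emph{sphere} is a submanifold $\Sigma=\varphi_T(S_pM)$ of $SM$, for some $p\in M$ and $T\in\R$. Its tangent spaces are $e_{-T}\otimes N$.
\end{itemize}
\end{notation}

The invariant objects $H$, $N$, $g$ and $\wro{\,}{\,}$ descend to the local orbit spaces of the flow, whose tangent bundles are identified with $\xi$.

\begin{proposition}\label{p.connection}
There is a unique pair of connections on $H$ and $N$, both denoted by $\nabla$, such that
\begin{itemize}
\item[(a)] $\nabla_X$ is the infinitesimal action of the flow;
\item[(b)] $\nabla$ preserves the Wronskian and the volume density of $g$; and
\item[(c)] $\nabla_AB-\nabla_BA\equiv[A,B]$ modulo $X$, for all sections $A,B$ of $\xi$.
\end{itemize}
It is the pull-back of a torsion-free connection on each local orbit space, so its curvature $R$ satisfies $R(X,\cdot)=0$. Moreover,
\begin{itemize}
\item[(i)] along a sphere with tangent spaces $h\otimes N$, the line $\R h$ is parallel;
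\item[(ii)] the tensors $\nabla e$, $\nabla g$ and $R$, and all their covariant derivatives, are bounded.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\nabla^0$ be the trivial connection on $H$ together with the connection on $N$ induced by the Cartan connection. Let $T^0\in\wedge^2\xi^*\otimes\xi$ be its torsion, computed modulo $X$. Adding $S\in\xi^*\otimes(\fsl(H)\oplus\fgl(N))$ to $\nabla^0$ changes the torsion by $\p S(A,B)=S(A)B-S(B)A$. For $T\in\wedge^2\xi^*\otimes\xi$, put
$$T_h(a,b):=\wro{h}{T(ha,hb)}\in N,$$
which is cubic in $h$. If $S^H$ is the $\fsl(H)$-component of $S$, then
\begin{equation}\label{e.kappa}
(\p S)_h(a,b)=\kappa_h(a)\,b-\kappa_h(b)\,a\quad\mbox{with}\quad \kappa_h(a)=\wro{h}{S^H(ha)h}.
\end{equation}
Every cubic map $h\mapsto\kappa_h\in N^*$ arises from some $S^H$.

A sphere with tangent spaces $h\otimes N$ is closed under Lie brackets. Along it, therefore,
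\begin{equation}\label{e.T0}
T^0_h(a,b)=\wro{h}{\nabla^0_{ha}h}\,b-\wro{h}{\nabla^0_{hb}h}\,a.
\end{equation}
The multiples of the $e_t$ contain an open subset of $H_v$. Since $T^0_h$ is polynomial in $h$, it has the form \eqref{e.kappa} for all $h$. After a first correction, we may thus assume that the torsion lies in the space $\{T\mid T_h=0\mbox{ for all }h\}$, whose dimension is
$$2m^2(2m-1)-2m^2(m-1)=2m^3.$$
The operator $\p$ maps $\xi^*\otimes\fgl(N)$ into this space. It does so injectively, as one sees by evaluating on $(ha,kb)$ with $h,k$ independent. The dimensions agree, so a second correction removes the torsion.

If $\p S=0$, then $\kappa_h=0$ by \eqref{e.kappa}, because $m\geq2$. This confines $S^H$ to a space of dimension $6m-4m=2m$, and $S^H$ determines $S$. Hence the kernel of $\p$ consists exactly of the tensors
$$S_\upsilon(ha)(kb)=\upsilon(ka)\,hb+\upsilon(hb)\,ka,\qquad \upsilon\in\xi^*.$$
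The trace of $S_\upsilon(ha)$ on $\xi$ is $(m+2)\upsilon(ha)$. So there is exactly one choice satisfying (b) and (c). By uniqueness it is invariant, and together with (a) this shows that $\nabla$ descends to the local orbit spaces.

Applying \eqref{e.T0} to $\nabla$ gives (i). Along $\xi$, the difference $\nabla-\nabla^0$ is a universal linear function of $T^0$, and along $X$ it involves only $K$. Both $T^0$ and $K$ are given by the torsion tensors of the Cartan connection. Thus (ii) follows from Definition \ref{d.bounded} (ii).
\end{proof}

We shall use two classical results on the Matsumoto tensor $\bM$, the trace-free part of the Cartan tensor viewed as a section of ${\rm Sym}^3N^*$. For (i), see \cite{MS}. Part (ii) combines the theorem of Matsumoto and H\=oj\=o \cite{MH} with the description of projectively flat Randers metrics (see \cite{BM} and \cite{CS}).

\begin{proposition}\label{p.Matsumoto}
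Let $F$ have scalar flag curvature and let $n\geq3$.
\begin{itemize}
\item[(i)] The components of $\bM$ in a parallel frame along a geodesic solve \eqref{e.Jacobi}. Thus $\bM$ defines an invariant section of $H\otimes{\rm Sym}^3N^*$.
\item[(ii)] If $\bM=0$ and $F$ is locally projectively flat, then $F$ is the sum of a Riemannian metric of constant curvature and a closed $1$-form.
\end{itemize}
\end{proposition}

\section{Curvature and projective flatness}\label{s.curvature}

Write $R^H$ and $R^N$ for the curvatures of $\nabla$ on $H$ and $N$. Both are trace-free. Put
$$\mu:=\nabla g\ \in\ \xi^*\otimes{\rm Sym}^2N^*.$$
Note that $\wro{h}{Lk}$ is symmetric in $h$ and $k$ when $L\in\fsl(H)$.

\begin{proposition}\label{p.curvature}
There are invariant tensors $P\in{\rm Sym}^2N^*\otimes\fsl(H)$ and $\rho\in\wedge^2N^*$, with bounded derivatives of all orders, such that
\begin{align}
R^H(ha,kb)\,l&=\wro{h}{k}P(a,b)\,l+\rho(a,b)\big(\wro{h}{l}k+\wro{k}{l}h\big),\label{e.RH}\\
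R^N(ha,hb)\,c&=\wro{h}{P(a,c)h}\,b-\wro{h}{P(b,c)h}\,a.\label{e.RN}
\end{align}
\end{proposition}

\begin{proof}
Decompose $R^H(ha,kb)=\wro{h}{k}P(a,b)+Q(h,k;a,b)$, where $P$ is symmetric, and $Q$ is symmetric in $h,k$ and skew in $a,b$. By Proposition \ref{p.connection} (i),
\begin{equation}\label{e.alpha}
\wro{h}{Q(h,h;a,b)h}=0
\end{equation}
for $h=e_t$, hence for all $h$. Fix $h,k$ with $\wro{h}{k}=1$ and set
$$\ell(a,b)=\wro{h}{Q(h,h;a,b)k},\qquad q(a,b)=\wro{h}{P(a,b)h}.$$
Polarizing \eqref{e.alpha} gives $\wro{h}{Q(h,k;a,b)h}=-\ell(a,b)$. Now evaluate the first Bianchi identity on $(ha,hb,kc)$ and take its Wronskian with $h$. The result is
$$R^N(ha,hb)c=-\ell(a,b)c-\big(q(b,c)-\ell(b,c)\big)a+\big(q(a,c)-\ell(a,c)\big)b.$$
The trace in $c$ yields $(m+2)\ell=0$, which proves \eqref{e.RN}. It also shows that $Q(h,h;a,b)$ annihilates $h$, so that it is a multiple of $l\mapsto\wro{h}{l}h$. Both endomorphisms are quadratic in $h$, so the factor does not depend on $h$. This is \eqref{e.RH}.
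\end{proof}

\begin{proposition}\label{p.flat}
Assume that $\rho=0$ and that
\begin{equation}\label{e.symmetric}
(\nabla_{ha}\mu)(kb)=(\nabla_{ka}\mu)(hb)\quad\mbox{for all } h,k\in H\mbox{ and }a,b\in N.
\end{equation}
Then the connection $D$ on $H\oplus N$ defined by $D_X=\nabla_X$ and
\begin{equation}\label{e.D}
D_{ha}(l,b)=\big(\nabla_{ha}l+P(a,b)h,\ \nabla_{ha}b+\wro{h}{l}a\big)
\end{equation}
is flat.
\end{proposition}

\begin{proof}
We work on a local orbit space. The block $H\to N$ of the curvature of $D$ vanishes because $\nabla$ is torsion-free. The block $H\to H$ vanishes by \eqref{e.RH} and the identity $\wro{k}{l}h-\wro{h}{l}k=-\wro{h}{k}l$. The block $N\to N$ is
$$W(ha,kb)c=R^N(ha,kb)c+\wro{h}{P(b,c)k}a-\wro{k}{P(a,c)h}b.$$
By \eqref{e.RN} it vanishes for $h=k$. Hence $W(ha,kb)=\wro{h}{k}W(a,b)$ with $W(a,b)$ symmetric. The block $H\to N$ of the Bianchi identity for $D$, evaluated on $(ha,hb,kc)$, gives $W(b,c)a=W(a,c)b$. So $W(a,b)c$ is symmetric in all three arguments.

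The Ricci identity reads $R^N(A,B)\cdot g=(\nabla_A\mu)(B)-(\nabla_B\mu)(A)$. Take the difference of its values on $(ha,kb)$ and on $(ka,hb)$. The left side becomes $2\wro{h}{k}W(a,b)\cdot g$, and the right side vanishes by \eqref{e.symmetric}. Thus $g(W(a,b)c,d)$ is skew in $c,d$ and symmetric in $a,b,c$. This forces $W=0$.

Let $Z$ be the remaining block $N\to H$. The two diagonal blocks of the Bianchi identity now state that
$$\sum_{\rm cyc}\wro{h}{Z(kb,lc)d}\,a=0\qquad\mbox{and}\qquad\sum_{\rm cyc}\wro{l}{l'}\,Z(ha,kb)c=0$$
for all $d\in N$ and $l'\in H$, the sums being cyclic over $(ha,kb,lc)$. The first, with $b=a$ and $c$ independent of $a$, gives $Z(ha,ka)=0$. Hence $Z(ha,kb)$ is symmetric in $h,k$. The second, with $k=l'=h$, gives $Z(ha,hb)=0$. Therefore $Z=0$.
\end{proof}

The next lemma uses the compactness of the spheres.

\begin{lemma}\label{l.parallel}
If $\mu=0$ and $\nabla\rho=0$ on all of $SM$, then $\rho=0$.
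\end{lemma}

\begin{proof}
Since $R^N$ is skew with respect to $g$, formula \eqref{e.RN} shows that $P(a,b)=0$ whenever $g(a,b)=0$. Thus $P=g\otimes P_0$ for a section $P_0$ of $\fsl(H)$. The form $\omega(ha,kb)=\wro{h}{k}g(a,b)$ is parallel and nondegenerate. The second Bianchi identity applied to \eqref{e.RH} gives $\omega\wedge\nabla P_0=0$. As $\xi$ has rank $2m\geq4$, it follows that $\nabla P_0=0$. In particular, $P_0$ commutes with $R^H$.

Suppose that $\rho\neq0$. Then the endomorphisms $R^H(ha,hb)$ span $\fsl(H)$, so $P_0=0$. By Proposition \ref{p.connection} (i), $\nabla$ induces a torsion-free connection on $S_pM$. It is flat, because $R^H(ea,eb)e=0$ and $R^N(ea,eb)=0$. Its developing map is a local diffeomorphism from the compact simply connected manifold $S_pM$ to $\R^m$, which is impossible.
\end{proof}

\section{Bounded solutions of the Jacobi equation}\label{s.Jacobi}

We begin with two preliminary lemmata. The first follows Warner's analysis of conjugate points of higher multiplicity \cite{Wa}. The second goes back to Green \cite{Gre}.

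\begin{lemma}\label{l.conjugate}
A nonzero solution of \eqref{e.Jacobi} has at most one zero.
\end{lemma}

\begin{proof}
Suppose not. Then for some $p$, the set $U$ of those $v\in S_pM$ for which $e\in H_v$ has a first positive zero $t(v)$ is nonempty. Zeros are simple, so $U$ is open and $t$ is smooth on $U$. All normal Jacobi fields that vanish at $0$ vanish at $t(v)$. Hence the map $E(v)=\exp_p(t(v)v)$ has differential $\rd t\otimes\varphi_{t(v)}v$.

Where $\rd t\neq0$, the image of $E$ is locally a curve, and the fibers of $E$ are the level sets of $t$, of dimension $m-1\geq1$. Along a fiber, the unit vector $\varphi_{t(v)}v$ is tangent to this curve at a fixed point, so it is constant. Then $v$ is constant along the fiber, which is absurd. Thus $t$ is locally constant. By continuity, each component of $U$ is then closed, so $U=S_pM$ and $t$ is constant. No geodesic from $p$ minimizes beyond this time. Hence $M$ is compact, contrary to our hypothesis.
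\end{proof}

\begin{lemma}\label{l.Green}
Let $h$ be a nonzero solution of \eqref{e.Jacobi}.
\begin{itemize}
\item[(i)] If $h$ has a zero, then it is unbounded as $t\to+\infty$. Consequently, the solutions bounded on $\R$ form a space of dimension at most one, and its nonzero elements have no zeros.
\item[(ii)] If $h$ has no zero in $[t-1,t+1]$, then $|h'(t)|\leq C|h(t)|$, where $C$ depends only on $\sup|K|$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), we may take $h=e_0$. Let $k=e_{-1}/e_{-1}(0)$. Both $h$ and $k$ are positive for $t>0$, and $(k/h)'=-h^{-2}$. Hence $\int_1^\infty h^{-2}<\infty$, and $h$ is unbounded. For (ii), the function $u=h'/h$ satisfies $u'=-u^2-K$. If $|u(t)|$ were large, then $u$ would blow up within time one, forward or backward.
\end{proof}

\begin{notation}\label{n.tau}
Consider the triple
$$\tau:=(\mu,\ \nabla\rho,\ \bM).$$
It is an invariant section of $H\otimes E$, where $E$ is a direct sum of tensor bundles of $N$. It is bounded together with its covariant derivatives. Put $\sO:=\{v\in SM\mid\tau(v)\neq0\}$, an invariant open set.

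Along a geodesic, the components of $\tau$ in a parallel frame of $E$ are bounded solutions of \eqref{e.Jacobi}. By Lemma \ref{l.Green} (i), we can write on $\sO$
$$\tau=\bj\otimes\tau_0,\qquad|\tau_0|=1,$$
where $\bj$ and $\tau_0$ are smooth invariant sections of $H$ and $E$, and $\bj$ is a positive solution. Its value at $t=0$ is the function $j:=|\wro{\tau}{e}|$. This function is bounded and has bounded differential on $\sO$. By Lemma \ref{l.Green} (ii),
\begin{equation}\label{e.Riccati}
|\tau|\leq C\,|\wro{\tau}{e}|\quad\mbox{on }SM.
\end{equation}
Along the geodesic of $v\in\sO$, write $j(t)=j(\varphi_tv)$ and put
$$s(t):=\int_0^tj^{-2},\qquad z:=js\in H_v.$$
Then $\wro{\bj}{z}=1$ and
\begin{equation}\label{e.et}
e_t=j(t)\,\big(z-s(t)\,\bj\big).
\end{equation}
Since $j$ is bounded, $s$ maps $\R$ onto $\R$.
\end{notation}

The goal of this section is the following.

\begin{theorem}\label{t.parallel}
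There is a section $\tau_1$ of $N^*\otimes E$ on $\sO$ such that
$$\nabla_{ha}\tau=\wro{\bj}{h}\ \bj\otimes\tau_1(a)\quad\mbox{for all }h\in H\mbox{ and }a\in N.$$
In particular, the line $\R\bj\subset H$ is parallel on $\sO$.
\end{theorem}

The proof consists of an estimate and three steps.

\begin{lemma}\label{l.sphere}
Let $v\in SM$, $a\in N_v$ and $T\geq1$. If $h\in H_v$ vanishes at time $-T$, then
$$|\wro{h}{\nabla_{ha}\tau}|\leq C\,T^{-1/4}\,|h|^2\,|a|,$$
with $C$ independent of $v$ and $T$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{e.small}
|\wro{h}{\tau}|\leq C\,T^{-1/2}|h|.
\end{equation}
This is trivial outside $\sO$. On $\sO$, we have $|\wro{\bj}{h}|\leq Cj(0)|h|$ by \eqref{e.Riccati}. On the other hand, integrating $(h/j)'=\wro{\bj}{h}j^{-2}$ from $-T$ to $0$ gives
$$\frac{|h(0)|}{j(0)}=|\wro{\bj}{h}|\int_{-T}^0j^{-2}\ \geq\ |\wro{\bj}{h}|\,\frac{T}{C}.$$
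Multiplying the two inequalities proves \eqref{e.small}.

Now let $|h|=|a|=1$, and let $\Sigma$ be the sphere through $v$ tangent to $h\otimes N$. By Proposition \ref{p.connection} (i), there is a curve $v(r)$ in $\Sigma$ starting at $v$, with velocity $h(r)\otimes a(r)$, where $h(r)$ and $a(r)$ are parallel extensions of $h$ and $a$. The manifold $\Sigma$ is compact and $\nabla-\nabla^0$ is bounded. So the curve is defined for $|r|\leq r_0$, and parallel transport along it changes norms by a factor of at most $2$, where $r_0>0$ is independent of $v$ and $T$.

Each $h(r)$ vanishes at time $-T$. By \eqref{e.small}, the section $\wro{h(r)}{\tau}$ is therefore $O(T^{-1/2})$. Its second covariant derivative in $r$ is bounded. Taylor's formula at $r=r_0T^{-1/4}$ gives the required bound on its first derivative.
\end{proof}

\begin{lemma}\label{l.step1}
There are smooth invariant sections $\lambda$ of $N^*$ and $\tau_1$ of $N^*\otimes E$ on $\sO$ such that
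\begin{equation}\label{e.step1}
\nabla_{ha}\tau=\lambda(a)\,h\otimes\tau_0+\wro{\bj}{h}\ \bj\otimes\tau_1(a).
\end{equation}
Moreover, $\nabla_{\bj a}\,\bj=\lambda(a)\,\bj$, and $|\lambda|$ is bounded and has zero derivative in the directions $\bj\otimes N$.
\end{lemma}

\begin{proof}
Fix $v\in\sO$, a vector $a\in N_v$ and a linear form on $E_v$, and extend the last two by parallel transport along the geodesic. Applying the linear form to $\wro{h}{\nabla_{ha}\tau}$ gives a quadratic form $q$ on $H_v$. Write
$$q(x\,\bj+y\,z)=c_0x^2+c_1xy+c_2y^2.$$
Since $\nabla\tau$ is invariant and bounded, \eqref{e.et} shows that
$$q(e_t)=j(t)^2\big(c_0s(t)^2-c_1s(t)+c_2\big)$$
is bounded. As $t\to+\infty$, we have $s\to\infty$, and $z=js$ is unbounded by Lemma \ref{l.Green} (i). Hence $c_0=0$.

Suppose that $c_1\neq0$. Then $j(t)^2s(t)\leq C$ for large $t$. For such $t$, consider the solution $h=z+s(t)\,\bj$. It vanishes at the negative time $t_-$ defined by $s(t_-)=-s(t)$. Its value at $t$ is $2j(t)s(t)$. By Lemma \ref{l.Green} (ii), its norm as an element of $H_{\varphi_tv}$ satisfies
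$$|h|^2\leq Cj(t)^2s(t)^2\leq Cs(t).$$
Lemma \ref{l.sphere}, applied at $\varphi_tv$ with $T=t-t_-\geq t$, gives
$$|c_1s(t)+c_2|=|q(h)|\leq C\,t^{-1/4}s(t).$$
This fails for large $t$. Hence $c_1=0$ and $q(h)=c_2\wro{\bj}{h}^2$.

It follows that $\nabla_{ha}\tau=h\otimes\Lambda(a)+\wro{\bj}{h}\,\bj\otimes\tau_1(a)$, where $\Lambda(a)$ is half the trace of $h\mapsto\nabla_{ha}\tau$. Modulo $\bj\otimes E$, the left side equals $\nabla_{ha}\bj\otimes\tau_0$. So $\Lambda=\lambda\otimes\tau_0$, which proves \eqref{e.step1}.

Since $\mu$ is a component of $\tau$, we have $\nabla_{\bj a}g=0$. From $\nabla_{\bj a}\tau=\lambda(a)\tau$ and $|\tau_0|=1$, we then get $\nabla_{\bj a}\bj=\lambda(a)\bj$. Finally, $\Lambda$ is defined on all of $SM$, and both $\Lambda$ and $\nabla\Lambda$ are invariant and bounded. The components of $\nabla\Lambda$ are thus bounded solutions of \eqref{e.Jacobi}, hence multiples of $\bj$. This means that $\nabla_{\bj a}\Lambda=0$. As $|\lambda|=|\Lambda|$, the last assertion follows.
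\end{proof}

\begin{lemma}\label{l.step2}
If $v\in\sO$ and $\lambda(v)\neq0$, then $\inf_{t\in\R}j(\varphi_tv)>0$.
\end{lemma}

\begin{proof}
The norms $|\lambda|$ and $|\tau_1|$ are constant along the orbit of $v$. In this proof, the constants may depend on them. At a point $w$ of the orbit, choose a unit vector $a$ with $\lambda(a)=|\lambda|$. As in the proof of Lemma \ref{l.sphere}, take the curve $w(r)$, $0\leq r\leq r_0$, in the fiber of $SM\to M$ through $w$, whose velocity is parallel and initially equal to $e\otimes a$. The parallel extension of $e$ remains a multiple of $e$.

By \eqref{e.Riccati}, we have $|\tau(w)|=|\bj|\leq Cj(w)$. Taylor's formula and \eqref{e.step1} give, in a parallel frame,
$$\tau(w(r))=r\,|\lambda|\ e\otimes\tau_0+O\big(j(w)+r^2\big).$$
The main term has zero Wronskian with $e$. So \eqref{e.Riccati} at $w(r)$ yields $r|\lambda|\leq C(j(w)+r^2)$. Fixing a small $r$, we obtain a positive lower bound for $j(w)$.
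\end{proof}

\begin{lemma}\label{l.step3}
We have $\lambda=0$ on $\sO$.
\end{lemma}

\begin{proof}
Let $\lambda^\sharp\in N$ be dual to $\lambda$. The vector field $Y:=\bj\otimes\lambda^\sharp$ on $\sO$ is invariant, so $[X,Y]=0$. We have $|Y|\leq Cj$, and $j$ has bounded differential. Hence
\begin{equation}\label{e.logj}
|Y(\log j)|\leq C.
\end{equation}
An integral curve of $Y$ thus has bounded speed and cannot reach $\{j=0\}$ in finite time. Since $SM$ is complete, $Y$ generates a flow $\psi_r$ on $\sO$, which commutes with $\varphi_t$. The function $\kappa:=|\lambda|^2$ is invariant under both flows by Lemma \ref{l.step1}.

Put $\be:=e/j$, so that $\wro{\bj}{\be}=1$. By \eqref{e.et} and Lemma \ref{l.step1},
$$\nabla_X\bj=0,\qquad\nabla_X\be=-j^{-2}\,\bj,\qquad\nabla_Y\bj=\kappa\,\bj,\qquad\nabla_Y\be=-\kappa\,\be+y\,\bj,$$
where $y=j^{-2}\wro{\nabla_Ye}{e}$ satisfies $|y|\leq C/j$. Since $R(X,\cdot)=0$, we have $\nabla_X\nabla_Y\be=\nabla_Y\nabla_X\be$. This equation reads
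\begin{equation}\label{e.scaling}
Y(j^{-2})=-2\kappa\,j^{-2}-Xy.
\end{equation}

Suppose that $\kappa(v)>0$. Let $j_->0$ be the infimum of $j$ on the orbit of $v$, from Lemma \ref{l.step2}, and let $j_+=\sup j$. Set
$$I(r,T):=\int_0^Tj^{-2}(\varphi_t\psi_rv)\,\rd t.$$
Fix $r_1>0$. By \eqref{e.logj}, we have $j(\varphi_t\psi_rv)\geq\exp(-Cr_1)\,j_-$ for $0\leq r\leq r_1$ and all $t$. So $y$ is bounded at these points. Integrating \eqref{e.scaling} in $t$ gives $\p_rI=-2\kappa I+O(1)$, uniformly in $T$. Therefore
$$\frac{T}{j_+^2}\ \leq\ I(r_1,T)\ \leq\ \exp(-2\kappa r_1)\,\frac{T}{j_-^2}+C(r_1).$$
Divide by $T$ and let $T\to\infty$. We obtain $j_-^2\leq\exp(-2\kappa r_1)\,j_+^2$ for every $r_1>0$, a contradiction.
\end{proof}

Theorem \ref{t.parallel} follows from Lemmata \ref{l.step1} and \ref{l.step3}.

\section{Proof of Theorem \ref{t.main}}\label{s.proof}

A metric $F_0+\rd f$ has the same unparametrized geodesics as $F_0$. So the metrics in (a) and (b) are projectively flat, and hence have scalar flag curvature. For the converse, we keep the notation of the previous sections.

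\begin{proposition}\label{p.Dflat}
We have $\rho=0$ on $SM$, and the connection $D$ in \eqref{e.D} is flat.
\end{proposition}

\begin{proof}
If $\sO$ is empty, this follows from Lemma \ref{l.parallel} and Proposition \ref{p.flat}. Assume that $\sO$ is nonempty and let $\sZ$ be the interior of its complement. Then $\sO\cup\sZ$ is dense in $SM$.

On $\sO$, the line $\R\bj$ is parallel by Theorem \ref{t.parallel}. So $R^H(ha,hb)\bj=2\rho(a,b)\wro{h}{\bj}h$ is a multiple of $\bj$ for every $h$, and $\rho=0$ there. On $\sZ$, both $g$ and $\rho$ are parallel. Hence the differential of the smooth function $|\rho|^2$ vanishes on a dense set. This function is therefore constant, and $\rho=0$ everywhere.

The symmetry \eqref{e.symmetric} holds on $\sO$ by Theorem \ref{t.parallel}, because $\mu$ is a component of $\tau$. It holds trivially on $\sZ$, and so everywhere by continuity. Now apply Proposition \ref{p.flat}.
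\end{proof}

Since $n\geq3$, the manifold $SM$ is simply connected. Thus $D$ identifies $H\oplus N$ with the trivial bundle with fiber $\R^{n+1}$. Each $H_v$ becomes a plane in $\R^{n+1}$, which is constant along the geodesic of $v$.

\begin{proposition}\label{p.develop}
The manifold $M$ can be identified with a convex domain $\Omega\subset\R^n$ in such a way that the geodesics are straight and the plane $H_v$ at $v=(x,y)$ is spanned by $(x,1)$ and $(y,0)$. If $\sO$ is nonempty, then $\Omega=\R^n$.
\end{proposition}

\begin{proof}
By \eqref{e.D} and Proposition \ref{p.connection} (i), the ray $\R_+e\subset\R^{n+1}$ is constant along each $S_pM$. This defines a map $\delta$ from $M$ to the sphere of rays $S^n$. Let $e^\circ\in H$ have initial values $(1,0)$. Then
\begin{equation}\label{e.ddelta}
D_Xe=-e^\circ\qquad\mbox{and}\qquad D_{e^\circ a}\,e\equiv a\ \mbox{ modulo }H.
\end{equation}
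Hence $\delta$ is a local diffeomorphism. It maps the geodesic of $v$ to the arc $\{\R_+e_t\}$ of the great circle in $H_v$.

By Lemma \ref{l.conjugate}, no two of the $e_t$ are proportional. Any two points of $M$ lie on a geodesic. So $\delta$ is injective, and its image is convex and contains no antipodal pair. The image therefore lies in an open hemisphere, which we identify with $\R^n\times\{1\}$.

If $v\in\sO$, then \eqref{e.et} and $s(\R)=\R$ show that the arc of $v$ is an open half circle, that is, a full line of $\R^n$. Since $\sO$ is open, $\Omega$ contains $n$ concurrent lines with independent directions. By convexity, $\Omega=\R^n$.
\end{proof}

\begin{proposition}\label{p.Minkowski}
If $\Omega=\R^n$, then $F(x,y)=F(0,y)+\rd f_x(y)$ for a smooth function $f$.
\end{proposition}

\begin{proof}
Fix $y\neq0$ and let $L\cong\R^n$ be the submanifold of $SM$ of unit vectors in the direction of $y$. Along $L$, the constant vector $\hat y=(y,0)$ is a section of $H$. From $D\hat y=0$ and \eqref{e.D}, we see that
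$$TL\subset\R X\oplus(\hat y\otimes N).$$

Consider the geodesic of a point of $L$. It is a full line, so the lines $\R e_t$ are exactly the lines of $H$ different from $\R\hat y$. Hence $\hat y$ is a solution of \eqref{e.Jacobi} without zeros, and every solution not proportional to it has a zero. By Lemma \ref{l.Green} (i), every bounded solution is a multiple of $\hat y$. In particular, $\mu(\hat y\,a)=0$, so $g$ is parallel along $L$.

Formula \eqref{e.et} holds with $\bj$ replaced by the positive solution $\pm\hat y$, and again $s(\R)=\R$. For parallel $a$ and $b$, the quadratic form $q(h)=\wro{h}{P(a,b)h}$ is bounded on the $e_t$. As for $c_0$ in the proof of Lemma \ref{l.step1}, this gives $q(\hat y)=0$. In other words, $P(a,b)\hat y\in\R\hat y$.

By \eqref{e.D}, the subbundle $\R\hat y\oplus N$ is therefore $D$-parallel along $L$. It is thus a fixed hyperplane of $\R^{n+1}$, which contains $\hat y$ but none of the planes $H_v$, $v\in L$. So it contains no point $(x,1)$, and it must be $\R^n\times\{0\}$. We obtain an isomorphism $N\cong\R^n/\R y$ along $L$, under which $\nabla$ is the trivial connection and $g$ is a constant inner product.

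By \eqref{e.ddelta}, this isomorphism is a scalar multiple of the natural one, $N_v\cong T_xM/\R y$. Under the latter, $g$ is proportional to the Hessian $F_{yy}(x,y)$. Consequently,
$$F_{y^iy^k}(x,y)=w(x,y)\,F_{y^iy^k}(0,y)$$
for a smooth function $w$ with $w(0,y)=1$. Since the geodesics are straight, Hamel's equations $F_{x^ly^k}=F_{x^ky^l}$ hold. Differentiating them in $y^i$ gives
$$w_{x^l}\,F_{y^iy^k}(0,y)=w_{x^k}\,F_{y^iy^l}(0,y).$$
The Hessian has rank $m\geq2$, so $w=1$. Thus $F(x,y)-F(0,y)$ is linear in $y$. By Hamel's equations again, this 1-form is closed, hence exact.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t.main}]
If $\sO$ is nonempty, then Propositions \ref{p.develop} and \ref{p.Minkowski} give (a). If $\sO$ is empty, then $\bM=0$, and $F$ is projectively flat by Proposition \ref{p.develop}. By Proposition \ref{p.Matsumoto} (ii), we have $F=F_0+\rd f$ with $F_0$ Riemannian of constant curvature. The metric $F_0$ is complete because $F\leq2F_0$. As $M$ is simply connected and noncompact, $F_0$ is Euclidean or hyperbolic.
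\end{proof}

\section{Homogeneous metrics and projective metrics}\label{s.homogeneous}

\begin{proof}[Proof of Theorem \ref{t.homogeneous}]
The metrics in (a) and (b) are projectively flat. Both are homogeneous, the second under the group of hyperbolic isometries fixing the center of $b$ at infinity. For the converse, we pass to the universal cover. It is homogeneous, hence forward complete with bounded geometry. So $F=F_0+\rd f$ as in Theorem \ref{t.main}.

Suppose first that $F_0$ is a Minkowski norm. Isometries of $F$ map lines to lines, so they are affine. The dual unit ball of $F$ at $x$ is the translate of the dual unit ball of $F_0$ by $\rd f_x$. After moving a linear form from $F_0$ to $\rd f$, we may assume that the barycenter of the latter ball is the origin. Then every isometry of $F$ preserves $\rd f$ and $F_0$ separately. It also preserves the Euclidean metric given by the John ellipsoid of that ball. By homogeneity, $\rd f$ has constant Euclidean length.

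If $\rd f\neq0$, the gradient curves of $f$ are therefore straight lines, along which the Hessian $A$ of $f$ satisfies $A'=-A^2$. A symmetric solution defined on all of $\R$ vanishes. Hence $f$ is affine and $F$ is a Minkowski norm.

Suppose now that $F_0$ is hyperbolic, of curvature $-k^2$. Isometries of $F$ preserve its even part $F_0$ and its odd part $\rd f$. So $|\rd f|$ is a constant, smaller than $1$ because $F>0$. If it is zero, we are done. Otherwise, the level sets of $f$ are parallel hypersurfaces. By homogeneity, their principal curvatures are constant on the whole space. Along the normal geodesics these satisfy $u'+u^2=k^2$, so they equal $\pm k$.

Cartan's identity \cite{Ca} states that if a hypersurface in curvature $-k^2$ has exactly two principal curvatures $u_1,u_2$, both constant, then $u_1u_2=k^2$. So $k$ and $-k$ cannot both occur. The level sets are thus parallel horospheres, and $\rd f=c\,\rd b$ with $|c|<1$.
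\end{proof}

\begin{proof}[Proof of Corollary \ref{c.Hilbert}]
A projectively flat metric has scalar flag curvature, so Theorem \ref{t.main} applies. It gives a diffeomorphism from $\Omega$ onto $\R^n$ or onto the unit ball, which carries the metric to the sum of an exact form and a norm or a multiple of the Klein metric. This diffeomorphism maps segments to segments. By the fundamental theorem of projective geometry, it is projective.
\end{proof}

\end{document}
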